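\documentclass[journal]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Lip}{\mathcal{L}}

\begin{document}
\title{Generators of pathwise stable semi-flows\\ in Banach spaces without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a continuous semigroup of nonexpansive maps on a closed convex set must be the solution flow of a differential equation. K\=omura proved in 1969 that in Hilbert space every such semigroup has a densely defined generator, and Baillon and Reich extended this to reflexive spaces with sufficiently smooth norms. Their proofs rely on the convergence of approximate resolvents, which can fail for non-smooth norms, and the case of a general uniformly convex space has remained open. We settle this case affirmatively.

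More generally, in every Banach space with uniform normal structure we show that the initial conditions with Lipschitz trajectories are dense, with an estimate whose constants do not depend on the space. It follows that the generator is densely defined, that it determines the semigroup, and that every trajectory is a limit of implicit Euler schemes for it. The proof uses constant distance and convexity arguments on short time intervals, which resemble those that Holding and Lestas used for the long time behaviour of saddle point dynamics.
\end{abstract}

\section{Introduction}
\IEEEPARstart{M}{any} evolution equations have the property that the distance between two solutions never grows. Examples include saddle point dynamics \cite{HL}, nonlinear diffusions and scalar conservation laws. This property, called pathwise stability in \cite{HL}, is usually deduced from the monotonicity or accretivity of a vector field \cite{Brezis}, \cite{CL1}. The converse problem asks whether every pathwise stable semi-flow on a closed convex set comes from a vector field. For linear semigroups this is one half of the Hille--Yosida theorem, and it is proved by averaging trajectories in time.

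In the nonlinear case an average of trajectories is no longer a trajectory, and it is not clear that even one Lipschitz trajectory exists. K\=omura \cite{Komura69} proved that in Hilbert space the generator is densely defined, which is the basis of the correspondence between such semi-flows and maximal monotone operators \cite{CP}, \cite{Brezis}. Baillon \cite{Baillon} extended the result to uniformly smooth spaces, and Reich \cite{Reich80}, \cite{Reich81} to reflexive spaces with a uniformly G\^ateaux differentiable norm. These proofs show that the resolvents of the difference quotients of the semi-flow converge. Crandall and Liggett \cite{CL2} showed that this convergence can fail already in a three dimensional normed space, although in finite dimensions compactness is a substitute for it. In uniformly convex spaces, Plant \cite{Plant} obtained differentiability results for semi-flows that are assumed to be generated by an accretive operator. To our knowledge it has remained open whether K\=omura's theorem holds in every uniformly convex space.

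The purpose of this paper is to prove that it does. We work in spaces with uniform normal structure, a class that contains both the uniformly convex and the uniformly smooth spaces, and we use neither smoothness nor compactness. The contributions are the following.
\begin{itemize}
\item We show that initial conditions with Lipschitz trajectories are dense, and we bound their distance from a given point in terms of the motion of that point.
\item We deduce that the generator is densely defined and that the semi-flow can be recovered from it. In uniformly convex spaces we also identify its domain exactly.
\end{itemize}

The geometric part of the proof resembles an idea of Holding and Lestas \cite{HL}, which has antecedents in \cite{DS}. They show that pathwise stability forces the limiting solutions of gradient dynamics to stay a constant distance apart, and that this property passes to convex combinations, which leaves only a very rigid form of motion. We apply two analogous steps to an arc of a trajectory whose initial point is close to its own time average. Distances along such an arc are nearly constant, and they remain so when convex combinations are taken. The result is a nearly diametral set in the sense of Brodskii and Milman \cite{BM}, so the arc must be small. This estimate replaces the convergence of resolvents. It allows a rapidly convergent sequence of corrections whose limit has a Lipschitz trajectory.

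Section~\ref{sec:prelim} contains definitions and the published facts that we use. The problem is stated in Section~\ref{sec:problem} and the results in Section~\ref{sec:main}. Section~\ref{sec:appl} gives two consequences. The proofs of the main results are in the appendices.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Throughout, $X$ is a real Banach space with dual $X^*$, and $C\subseteq X$ is non-empty, closed and convex. We write $\Conv E$ and $\diam E$ for the convex hull and the diameter of a set $E$. A norming functional for $w\in X$ is an element $\varphi\in X^*$ with $\|\varphi\|\le1$ and $\varphi(w)=\|w\|$. One always exists by the Hahn--Banach theorem.

\subsection{Geometry}
The space $X$ is \emph{uniformly convex} if for each $\eta>0$ there is $\delta>0$ such that $\|a\|,\|b\|\le1$ and $\|a+b\|/2>1-\delta$ imply $\|a-b\|<\eta$.

\begin{definition}[Uniform normal structure]
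The space $X$ has \emph{uniform normal structure} if there is $\kappa\in(0,1)$ such that every non-empty bounded closed convex set $E\subset X$ contains a point $c$ with
\begin{equation}\label{eq:uns}
\|w-c\|\le\kappa\diam E\quad\text{for all }w\in E .
\end{equation}
\end{definition}

We use three published facts.
\begin{enumerate}
\item[(F1)] Uniformly convex spaces and uniformly smooth spaces have uniform normal structure \cite{Bynum}, \cite{GL}. In Hilbert space one can take $\kappa=1/\sqrt2$ (see \cite{Bynum}).
\item[(F2)] A Banach space with uniform normal structure is reflexive \cite{Maluta}.
\item[(F3)] A Lipschitz map from an interval into a reflexive Banach space is differentiable in norm almost everywhere \cite{Komura67}.
\end{enumerate}

\subsection{Dynamical systems}
\begin{definition}[Pathwise stable semi-flow]
A \emph{semi-flow} on $C$ is a family of maps $S(t):C\to C$, $t\ge0$, such that $S(0)$ is the identity, $S(t+s)=S(t)S(s)$, and $t\mapsto S(t)x$ is continuous for each $x\in C$. It is \emph{pathwise stable} if
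\[
\|S(t)x-S(t)y\|\le\|x-y\|\quad\text{for all }t\ge0,\ x,y\in C .
\]
\end{definition}

The motion of a point $x\in C$ is measured by
\begin{gather*}
\Phi_x(t)=\|S(t)x-x\|,\qquad \omega_x(t)=\max_{0\le s\le t}\Phi_x(s),\\
\ell(x)=\sup_{t>0}\Phi_x(t)/t\in[0,\infty].
\end{gather*}
By continuity, $\omega_x(t)\to0$ as $t\to0$. We set
\[
\Lip=\{x\in C:\ell(x)<\infty\}.
\]

\begin{definition}[Accretive operator]
A map $A:D(A)\subseteq X\to X$ is \emph{accretive} if
$\|x-y\|\le\|x-y+\mu(Ax-Ay)\|$ for all $x,y\in D(A)$ and $\mu>0$.
\end{definition}
In Hilbert space accretivity is the same as monotonicity.

\section{Problem formulation}\label{sec:problem}
Let $S$ be a pathwise stable semi-flow on $C$. There is one natural candidate for its vector field.

\begin{definition}[Generator]
The (negative) \emph{generator} of $S$ is
\begin{equation}\label{eq:gen}
Ax=\lim_{t\downarrow0}\frac{x-S(t)x}{t},
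\end{equation}
defined on the set $D(A)$ of those $x\in C$ for which the limit exists in norm.
\end{definition}

The associated differential equation is
\begin{equation}\label{eq:ode}
\dot u(t)+Au(t)=0 .
\end{equation}
A \emph{strong solution} is a locally Lipschitz map $u:[0,\infty)\to C$ such that, for almost every $t$, the derivative $\dot u(t)$ exists, $u(t)\in D(A)$, and \eqref{eq:ode} holds.

The problem is to decide whether $D(A)$ is dense in $C$, and whether $S$ can be recovered from \eqref{eq:ode}. Some hypothesis on $X$ is needed, since the generator need not be densely defined in non-reflexive spaces \cite{CL1}. In a reflexive space, (F3) reduces the problem to the density of $\Lip$, and this is where the difficulty lies.

\section{Main Results}\label{sec:main}
From now on $S$ is a pathwise stable semi-flow on $C$. We begin with some standard consequences of pathwise stability, which hold in any Banach space.

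\begin{lemma}\label{lem:basic}
For $x,y\in C$ and $s,t\ge0$ the following hold.
\begin{enumerate}
\item[(i)] $\|S(t)x-S(s)x\|\le\Phi_x(|t-s|)$, and $\Phi_x$ is subadditive.
\item[(ii)] $|\Phi_x(t)-\Phi_y(t)|\le2\|x-y\|$.
\item[(iii)] $\ell(S(t)x)\le\ell(x)=\lim_{r\downarrow0}\Phi_x(r)/r$.
\end{enumerate}
\end{lemma}

Thus $\Lip$ is the set of points with Lipschitz trajectories, and it is invariant under $S$. Moreover $D(A)\subseteq\Lip$, and $\|Ax\|=\ell(x)$ for $x\in D(A)$.

Our first result produces points of $\Lip$ near any given point.

\begin{theorem}\label{thm:lip}
Let $X$ have uniform normal structure. Let $x\in C$, $H>0$, $\lambda>0$ and
\begin{equation}\label{eq:L}
L>\omega_x(H)\Big(\frac1H+\frac2\lambda\Big).
\end{equation}
Then there is $y\in C$ such that
\[
\|y-x\|\le\lambda L\qquad\text{and}\qquad \ell(y)\le L .
\]
In particular, $\Lip$ is dense in $C$.
\end{theorem}
Theorem~\ref{thm:lip} is proved in Appendices~\ref{app:geom} and~\ref{app:constr}.

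\begin{remark}
The constant $\kappa$ does not appear in the estimate. The geometry of $X$ is used only to remove oscillations on very short time scales, at a cost that can be made arbitrarily small.
\end{remark}

The second result answers the problem of Section~\ref{sec:problem}.

\begin{theorem}\label{thm:gen}
Let $X$ have uniform normal structure, and let $A$ be the generator of $S$.
\begin{enumerate}
\item[(i)] $A$ is accretive and $D(A)$ is dense in $C$.
\item[(ii)] For $x\in\Lip$, the trajectory $t\mapsto S(t)x$ is the unique strong solution of \eqref{eq:ode} with $u(0)=x$.
\item[(iii)] No other pathwise stable semi-flow on $C$ has generator~$A$.
\item[(iv)] Let $x\in C$, $T>0$ and $\eta>0$. For all sufficiently large $N$, with $h=T/N$, there are $x_0,\dots,x_N\in D(A)$ such that
\begin{equation}\label{eq:euler}
\sum_{i=1}^N\|x_i-x_{i-1}+hAx_i\|<\eta
\end{equation}
and $\|x_i-S(t)x\|<\eta$ whenever $t\ge0$ and $|t-ih|\le h$.
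\end{enumerate}
\end{theorem}
Theorem~\ref{thm:gen} is proved in Appendix~\ref{app:gen}.

\begin{remark}
Part (iv) says that every trajectory is a mild solution of \eqref{eq:ode}, that is, a limit of implicit Euler schemes with vanishing total error \cite{Kobayashi}. In this sense every pathwise stable semi-flow on $C$ is generated by an accretive operator.
\end{remark}

\begin{remark}[Scope]\label{rem:scope}
Under their smoothness hypotheses, Baillon and Reich obtain more than a densely defined generator. They construct a multivalued accretive operator for which the implicit Euler steps can be solved exactly (the range condition). We do not prove this in the non-smooth case. Also, Reich's class of spaces and ours are different, and neither result covers all reflexive spaces.
\end{remark}

The following examples illustrate the hypotheses.

\begin{example}$\ $
\begin{enumerate}
\item The space $\ell_2$ with the norm $(\|x\|_2^2+\|x\|_\infty^2)^{1/2}$ is uniformly convex, so Theorem~\ref{thm:gen} applies. The norm is not G\^ateaux differentiable at $(1,1,0,\dots)$, so the results of \cite{Baillon}, \cite{Reich80}, \cite{Reich81} do not.
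\item Let $|\cdot|$ be a Hilbert norm, and let $\|\cdot\|$ be any norm with $|x|\le\|x\|\le\beta|x|$, where $\beta<\sqrt2$. By (F1), condition \eqref{eq:uns} holds with $\kappa=\beta/\sqrt2$. K\=omura's theorem therefore survives every such change of norm, whether or not the new norm is smooth or strictly convex.
\item Convexity of $C$ cannot be omitted. In complex $\ell_2$ let $(S(t)x)_k=e^{i4^kt}x_k$, and consider the compact invariant set on which $|x_k|=2^{-k}$ for all $k\ge1$. There $\Phi_x(\pi4^{-k})\ge2^{1-k}$, so no trajectory is Lipschitz.
\end{enumerate}
\end{example}

\subsection{Uniformly convex spaces}
Under uniform convexity the domain of the generator can be identified, and \eqref{eq:ode} holds at every time with a right derivative.

\begin{theorem}\label{thm:uc}
Let $X$ be uniformly convex. Then $D(A)=\Lip$, and this set is dense in $C$ and invariant under $S$. For $x\in D(A)$,
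\[
\frac{d^+}{dt}S(t)x+AS(t)x=0\quad\text{for all }t\ge0,
\]
and $t\mapsto\|AS(t)x\|$ is non-increasing.
\end{theorem}
Theorem~\ref{thm:uc} is proved in Appendix~\ref{app:gen}. The right differentiability is analogous to a result of Plant \cite{Plant}, who assumes a generating operator to be given. The new assertion is the density.

\section{Applications}\label{sec:appl}
The estimate in Theorem~\ref{thm:lip} shows that two formulas, previously available when a generating operator with the range condition is known, hold for every pathwise stable semi-flow in our setting. In this section $X$ has uniform normal structure. We use the following consequence of Theorem~\ref{thm:gen}(ii) and Lemma~\ref{lem:basic}(iii): each $y\in\Lip$ is a limit of points $y'=S(s)y\in D(A)$ with $\|Ay'\|\le\ell(y)$.

The first formula compares the modulus of continuity of a trajectory with approximation from $D(A)$. In Hilbert space estimates of this type are due to D.~Br\'ezis \cite{DBrezis}.

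\begin{corollary}
For all $x\in C$ and $t>0$,
\[
\tfrac12\,\omega_x(t)\le\inf_{y\in D(A)}\big(\|x-y\|+t\|Ay\|\big)\le6\,\omega_x(t).
\]
\end{corollary}
\begin{proof}
Lemma~\ref{lem:basic} gives $\omega_x(t)\le2\|x-y\|+t\|Ay\|$ for $y\in D(A)$. For the upper bound, apply Theorem~\ref{thm:lip} with $H=\lambda=t$ and let $L$ decrease to $3\omega_x(t)/t$.
\end{proof}

The second formula is a continuous time counterpart of a theorem of Kohlberg and Neyman \cite{KN}.

\begin{corollary}
For all $x\in C$,
\[
\lim_{t\to\infty}\frac{\|S(t)x-x\|}{t}=\inf_{y\in D(A)}\|Ay\| .
\]
\end{corollary}
\begin{proof}
The limit $v$ exists because $\Phi_x$ is continuous and subadditive. By Lemma~\ref{lem:basic}(ii) it does not depend on $x$, so $v\le\ell(y)=\|Ay\|$ for all $y\in D(A)$. Conversely, $\omega_x(H)/H\to v$ as $H\to\infty$. Hence any $L>v$ satisfies \eqref{eq:L} if first $H$ and then $\lambda$ are chosen large enough, and Theorem~\ref{thm:lip} gives a point with $\ell(y)\le L$.
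\end{proof}

\section{Conclusion}
Every pathwise stable semi-flow on a closed convex subset of a uniformly convex Banach space, or more generally of a space with uniform normal structure, has a densely defined accretive generator from which it can be recovered. No smoothness of the norm is required, because the proof never shows that approximate resolvents converge. It needs only that their trajectories oscillate little, and this follows from a constant distance argument on short time intervals. The extension to all reflexive spaces, and the range condition for non-smooth norms, are not settled here.

\appendices
\section*{Outline of the proofs}
For $h>0$ define the time average
\[
T_hx=\frac1h\int_0^hS(s)x\,ds .
\]
Since $C$ is closed and convex, $T_h$ maps $C$ into itself, and it is nonexpansive.
\begin{itemize}
\item Appendix~\ref{app:geom} shows that a point which is nearly fixed by $T_h$ is nearly fixed by every $S(t)$ with $t\le h$ (Proposition~\ref{prop:osc}). This is the only step in the proof of Theorem~\ref{thm:lip} that uses the geometry of $X$.
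\item Appendix~\ref{app:constr} applies this to a resolvent of $T_h$. The result is a point whose trajectory is Lipschitz up to an additive error that is as small as we wish (Proposition~\ref{prop:step}). Iteration removes the error and gives Theorem~\ref{thm:lip}.
\item Appendix~\ref{app:gen} derives Theorems~\ref{thm:gen} and~\ref{thm:uc}.
\end{itemize}

\section{Geometry of short arcs}\label{app:geom}
We first give the proof of the elementary estimates.

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
For $t\ge s$ we have $S(t)x=S(s)S(t-s)x$, so the inequality in (i) follows from pathwise stability. Subadditivity, (ii) and the inequality in (iii) follow from pathwise stability and the triangle inequality. For $t,r>0$ write $t=kr+r'$ with $k$ an integer and $0\le r'<r$. Then
\[
\Phi_x(t)\le k\Phi_x(r)+\omega_x(r)\le t\,\Phi_x(r)/r+\omega_x(r).
\]
Hence $\Phi_x(t)/t\le\liminf_{r\downarrow0}\Phi_x(r)/r$ for every $t>0$, which proves the equality in (iii).
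\end{proof}

For the rest of this appendix fix $z\in C$ and $h>0$, and put
\begin{gather*}
u(s)=S(s)z,\qquad \rho=\|z-T_hz\|,\qquad \Delta=\omega_z(h),\\
g(s)=\Delta-\Phi_z(s),\qquad I=[0,h/2].
\end{gather*}
Then $g\ge0$ on $[0,h]$, and Lemma~\ref{lem:basic}(i) gives
\begin{equation}\label{eq:diam}
\|u(t)-u(s)\|\le\Delta\quad\text{for all }s,t\in[0,h].
\end{equation}
The next lemma says that, when $\rho$ is small, most of the first half of the arc lies at an almost constant distance from $z$.

\begin{lemma}\label{lem:const}
The mean of $g$ over $I$ is at most $2\rho$.
\end{lemma}
\begin{proof}
Choose $t_0\in[0,h]$ with $\Phi_z(t_0)=\Delta$. By Lemma~\ref{lem:basic}(i),
\[
\Delta\le\rho+\|u(t_0)-T_hz\|
\le\rho+\frac1h\int_0^h\Phi_z(|t_0-s|)\,ds .
\]
This can be written as
\[
\int_0^{t_0}g(s)\,ds+\int_0^{h-t_0}g(s)\,ds\le h\rho .
\]
Both integrands are non-negative, and one of the two intervals contains $I$. Hence $\int_Ig\le h\rho$.
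\end{proof}

We now pass from points of the arc to their convex combinations.

\begin{lemma}\label{lem:conv}
For every $n\ge2$ there are $s_1,\dots,s_n\in I$ such that, for each $i$,
\[
\dist\big(u(s_i),\Conv\{u(s_j):j\ne i\}\big)\ge\Delta-6n^2\rho .
\]
\end{lemma}
\begin{proof}
Let $d_i(s_1,\dots,s_n)$ denote the left-hand side. It is a continuous function on $I^n$, and $d_i\le\Delta$ by \eqref{eq:diam}.

Fix $i$, and fix the value $s_i=t\in I$. Let $\varphi$ be a norming functional for $u(t)-z$, and define
\[
e(s)=\Delta-\varphi\big(u(t)-u(s)\big),\qquad s\in[0,h].
\]
By \eqref{eq:diam} we have $e\ge0$. By linearity of $\varphi$,
\begin{align*}
\frac1h\int_0^he(s)\,ds&=\Delta-\varphi\big(u(t)-T_hz\big)\\
&=g(t)-\varphi(z-T_hz)\le g(t)+\rho .
\end{align*}
The mean of $e$ over $I$ is therefore at most $2(g(t)+\rho)$.

If $c\in\Conv\{u(s_j):j\ne i\}$, then
\[
\|u(t)-c\|\ge\varphi(u(t)-c)\ge\Delta-\sum_{j\ne i}e(s_j).
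\]
Thus $\Delta-d_i\le\sum_{j\ne i}e(s_j)$. With $s_i=t$ still fixed, the mean of $\Delta-d_i$ over the other $n-1$ variables is at most $2(n-1)(g(t)+\rho)$. This bound no longer involves $\varphi$, so we may average it over $t\in I$. By Lemma~\ref{lem:const}, the mean of $\Delta-d_i$ over $I^n$ is at most $6(n-1)\rho$.

It follows that $\sum_{i=1}^n(\Delta-d_i)\le6n^2\rho$ at some point of $I^n$. Each term of the sum is non-negative, so each satisfies the same bound.
\end{proof}

Uniform normal structure excludes such configurations unless $\Delta$ is comparable to $\rho$.

\begin{proposition}\label{prop:osc}
Let $X$ have uniform normal structure. There is a constant $K$, depending only on $\kappa$, such that
\[
\omega_z(h)\le K\|z-T_hz\|\quad\text{for all }z\in C,\ h>0 .
\]
\end{proposition}
\begin{proof}
Choose $n\ge2$ so large that $\kappa'=\kappa n/(n-1)<1$, and take $s_1,\dots,s_n$ from Lemma~\ref{lem:conv}. The compact convex set $E=\Conv\{u(s_1),\dots,u(s_n)\}$ has diameter at most $\Delta$. By \eqref{eq:uns} there is a convex combination $c=\sum_j\alpha_ju(s_j)$ with $\|u(s_i)-c\|\le\kappa\Delta$ for all $i$.

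Choose $i$ with $\alpha_i\le1/n$. Then
\[
u(s_i)-c=(1-\alpha_i)(u(s_i)-c')
\]
for some $c'\in\Conv\{u(s_j):j\ne i\}$. Consequently
\[
\Delta-6n^2\rho\le\|u(s_i)-c'\|\le\frac{\kappa\Delta}{1-1/n}=\kappa'\Delta ,
\]
and we can take $K=6n^2/(1-\kappa')$.
\end{proof}

\section{Construction of Lipschitz trajectories}\label{app:constr}
The next two lemmas hold in any Banach space. The first is a maximum principle for a renewal inequality.

\begin{lemma}\label{lem:max}
Let $0<h<H$ and $a\in\mathbb{R}$. Let $f:[0,H]\to\mathbb{R}$ be continuous and satisfy
\[
f(t)\le\frac1h\int_0^hf(t-s)\,ds+\frac{ah}{2}\quad\text{for }h\le t\le H .
\]
Then $f(t)\le at+\max_{0\le s\le h}(f(s)-as)$ for all $t\in[0,H]$.
\end{lemma}
\begin{proof}
The function $p(t)=f(t)-at$ satisfies $p(t)\le\frac1h\int_0^hp(t-s)\,ds$ for $h\le t\le H$. Let $t_0$ be the smallest point at which $p$ attains its maximum on $[0,H]$. If $t_0>h$, then $p(t_0-s)<p(t_0)$ for all $s\in(0,h]$, which contradicts this inequality. Hence $t_0\le h$.
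\end{proof}

Let $y\in C$ and $H,\lambda>0$. For $0<h<\min(H,2\lambda)$ put $\varepsilon=h/(2\lambda)$. By the contraction principle there is a unique $z_h\in C$ with
\begin{equation}\label{eq:res}
z_h=\varepsilon y+(1-\varepsilon)T_hz_h .
\end{equation}
This is K\=omura's approximate resolvent \cite{Komura69}, with $T_h$ in place of $S(h)$. Equations of the same form, with long averaging times, are used in \cite{ST} to approximate fixed points. Put
\[
a_h=\frac{\|z_h-y\|}{(1-\varepsilon)\lambda}.
\]
From \eqref{eq:res} we have $z_h-T_hz_h=\varepsilon(y-T_hz_h)$ and $y-z_h=(1-\varepsilon)(y-T_hz_h)$. Therefore
\begin{equation}\label{eq:ah}
\|z_h-T_hz_h\|=\frac{a_hh}{2},\qquad\|z_h-y\|\le\lambda a_h .
\end{equation}
The second estimate below adapts an argument of \cite{KN}.

\begin{lemma}\label{lem:res}
With this notation,
\begin{gather}
\Phi_{z_h}(t)\le a_ht+\omega_{z_h}(h)\quad\text{for all }t\ge0,\label{eq:speed}\\
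\limsup_{h\downarrow0}a_h\le\omega_y(H)\Big(\frac1H+\frac2\lambda\Big).\label{eq:limsup}
\end{gather}
\end{lemma}
\begin{proof}
Write $z=z_h$.

\textbf{Step 1: proof of \eqref{eq:speed}.} For $t\ge h$, Lemma~\ref{lem:basic}(i) and \eqref{eq:ah} give
\begin{align*}
\Phi_z(t)&\le\|S(t)z-T_hz\|+\|T_hz-z\|\\
&\le\frac1h\int_0^h\Phi_z(t-s)\,ds+\frac{a_hh}{2}.
\end{align*}
Apply Lemma~\ref{lem:max} on arbitrarily long intervals, and use $a_h\ge0$.

\textbf{Step 2: proof of \eqref{eq:limsup}.} Put $r=\|z-y\|$, $M=\omega_y(H)$ and $f(t)=\|S(t)y-z\|$. By the triangle inequality,
\begin{equation}\label{eq:fb}
\begin{aligned}
f(t)&\ge r-M&&\text{for }0\le t\le H,\\
f(t)&\le r+\omega_y(h)&&\text{for }0\le t\le h .
\end{aligned}
\end{equation}
Let $h\le t\le H$ and $F(t)=\frac1h\int_0^hf(t-s)\,ds$. Pathwise stability gives $\|S(t)y-S(s)z\|\le f(t-s)$ for $0\le s\le h$, so $\|S(t)y-T_hz\|\le F(t)$. Using \eqref{eq:res}, and then $F(t)\ge r-M$, we obtain
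\[
f(t)\le\varepsilon M+(1-\varepsilon)F(t)\le F(t)-\varepsilon(r-2M).
\]
Let $b=(r-2M)/\lambda$, so that $\varepsilon(r-2M)=bh/2$. If $b>0$, then Lemma~\ref{lem:max} with $a=-b$, together with \eqref{eq:fb}, yields
\[
r-M\le f(H)\le-bH+r+\omega_y(h)+bh .
\]
Hence $b\le(M+\omega_y(h))/(H-h)$. This bound is trivially true when $b\le0$. In either case
\[
(1-\varepsilon)a_h=\frac r\lambda\le\frac{2M}{\lambda}+\frac{M+\omega_y(h)}{H-h}.
\]
As $h\downarrow0$, both $\varepsilon$ and $\omega_y(h)$ tend to zero, and \eqref{eq:limsup} follows.
\end{proof}

The last term in \eqref{eq:speed} is the one that Appendix~\ref{app:geom} controls.

\begin{proposition}\label{prop:step}
Let $X$ have uniform normal structure. Let $y\in C$, $H,\lambda>0$ and $L>\omega_y(H)(1/H+2/\lambda)$. Then for every $D>0$ there is $z\in C$ with
\[
\|z-y\|\le\lambda L,\qquad\Phi_z(t)\le Lt+D\quad\text{for all }t\ge0 .
\]
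\end{proposition}
\begin{proof}
By \eqref{eq:limsup} we can choose $h$ so small that $a_h\le L$ and $KLh/2\le D$. Proposition~\ref{prop:osc} and \eqref{eq:ah} then give $\omega_{z_h}(h)\le Ka_hh/2\le D$. By \eqref{eq:ah} and \eqref{eq:speed}, the point $z=z_h$ has both properties.
\end{proof}

Since $D$ can be prescribed freely, each application of Proposition~\ref{prop:step} can be made accurate enough for the next one to be very short.

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
All parameters are fixed in advance. Choose
\[
\omega_x(H)\Big(\frac1H+\frac2\lambda\Big)<L_0<L_1<L_2<\dots<L ,
\]
and positive numbers $\lambda_1,\lambda_2,\dots$ with
\begin{equation}\label{eq:sum}
\lambda L_0+L\sum_{k\ge1}\lambda_k\le\lambda L .
\end{equation}
For each $k\ge1$ choose $H_k>0$ such that $L_{k-1}(1+2H_k/\lambda_k)<L_k$. Then choose $D_{k-1}\in(0,1/k)$ so small that
\begin{equation}\label{eq:choice}
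(L_{k-1}H_k+D_{k-1})\Big(\frac1{H_k}+\frac2{\lambda_k}\Big)<L_k .
\end{equation}

We construct points $y_k\in C$, $k\ge0$, with
\begin{equation}\label{eq:ind}
\Phi_{y_k}(t)\le L_kt+D_k\quad\text{for all }t\ge0 .
\end{equation}
Proposition~\ref{prop:step}, applied at $x$ with parameters $H,\lambda,L_0,D_0$, gives $y_0$ with $\|y_0-x\|\le\lambda L_0$. Suppose that $y_{k-1}$ has been constructed. Then $\omega_{y_{k-1}}(H_k)\le L_{k-1}H_k+D_{k-1}$. By \eqref{eq:choice}, Proposition~\ref{prop:step} applies at $y_{k-1}$ with parameters $H_k,\lambda_k,L_k,D_k$. It gives a point $y_k$ that satisfies \eqref{eq:ind} and $\|y_k-y_{k-1}\|\le\lambda_kL$.

By \eqref{eq:sum}, the sequence $(y_k)$ converges to a point $y\in C$ with $\|y-x\|\le\lambda L$. Since $D_k\to0$, Lemma~\ref{lem:basic}(ii) and \eqref{eq:ind} give $\Phi_y(t)\le Lt$ for all $t\ge0$. Thus $\ell(y)\le L$.

Finally, take $H=\lambda$ and $L=1+3\omega_x(\lambda)/\lambda$. We obtain a point of $\Lip$ within distance $\lambda+3\omega_x(\lambda)$ of $x$, and this distance tends to zero with $\lambda$.
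\end{proof}

\section{The generator}\label{app:gen}
Once $\Lip$ is known to be dense, the remaining arguments are classical in nature. We include them for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $y\in\Lip$ and $v(t)=S(t)y$. By (F2) and (F3), $v$ is differentiable almost everywhere. At each time of differentiability, the semigroup property and \eqref{eq:gen} give $v(t)\in D(A)$ and $\dot v(t)=-Av(t)$. Thus $v$ is a strong solution.

(i) Taking such times $t$ close to $0$ shows that $\Lip$ lies in the closure of $D(A)$. Density now follows from Theorem~\ref{thm:lip}. Put $A_tx=(x-S(t)x)/t$. For $x,x'\in D(A)$ and $\mu,t>0$,
\begin{align*}
&\|x-x'+\mu(A_tx-A_tx')\|\\
&\quad\ge\Big(1+\frac\mu t\Big)\|x-x'\|-\frac\mu t\|S(t)x-S(t)x'\|\ge\|x-x'\| .
\end{align*}
Letting $t\downarrow0$ shows that $A$ is accretive.

(ii) Existence was shown above. Let $u$ be any strong solution with $u(0)=x\in\Lip$, and put $d(t)=\|u(t)-S(t)x\|$. For almost every $t$,
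\[
u(t+r)=u(t)-rAu(t)+o(r)=S(r)u(t)+o(r)
\]
as $r\downarrow0$. Pathwise stability then gives $d(t+r)\le d(t)+o(r)$. The function $d$ is locally Lipschitz, its derivative is non-positive almost everywhere, and $d(0)=0$. Hence $d=0$.

(iii) Let $S'$ be a pathwise stable semi-flow on $C$ with generator $A$. For $x\in D(A)$, both $S(t)x$ and $S'(t)x$ are strong solutions of \eqref{eq:ode}, so they coincide by (ii). Since $D(A)$ is dense and the maps are continuous, $S'=S$.

(iv) Choose $y\in\Lip$ with $\|y-x\|<\eta/2$, and let $v(t)=S(t)y$. For $\theta\in(0,h)$ put $x_i=v(\theta+ih)$. For almost every $\theta$, the curve $v$ is differentiable at all of the times $\theta+ih$, and then $x_i\in D(A)$. The mean over $\theta\in(0,h)$ of the sum in \eqref{eq:euler} equals
\[
\int_h^{T+h}\Big\|\frac{v(t)-v(t-h)}{h}-\dot v(t)\Big\|\,dt .
\]
The integrand is bounded by $2\ell(y)$ and tends to zero almost everywhere as $h\downarrow0$. Hence \eqref{eq:euler} holds for some admissible $\theta$ when $N$ is large. If $t\ge0$ and $|t-ih|\le h$, then $\|x_i-S(t)x\|\le2h\ell(y)+\|y-x\|$, which is less than $\eta$ for large $N$.
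\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uc}]
By (F1), Theorem~\ref{thm:lip} and Lemma~\ref{lem:basic}(iii), it suffices to prove that $\Lip\subseteq D(A)$. Let $x\in\Lip$, $L=\ell(x)$ and $u(t)=S(t)x$. The case $L=0$ is trivial, so let $0<\delta<L$.

The function $\Phi_x$ is Lipschitz, and $\Phi_x(t_1)>(L-\delta)t_1$ for some $t_1>0$. Hence $\Phi_x'>L-\delta$ on a set of positive measure. Choose $t>0$ in this set at which $u$ is differentiable, and let $\varphi$ be a norming functional for $u(t)-x$. The function $s\mapsto\Phi_x(s)-\varphi(u(s)-x)$ is non-negative and vanishes at $t$. Its derivative there is therefore zero, so
\[
\varphi(\dot u(t))=\Phi_x'(t)>L-\delta .
\]
For $r>0$, pathwise stability gives
\[
\varphi\big(u(t+r)-u(r)\big)\le\|u(t)-x\|=\varphi\big(u(t)-x\big).
\]
With $q(r)=(u(r)-x)/r$, this rearranges to
\[
\varphi(q(r))\ge\varphi\Big(\frac{u(t+r)-u(t)}{r}\Big).
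\]
The right-hand side exceeds $L-\delta$ for all small $r$. Thus, for all small $r,r'>0$,
\[
\|q(r)\|\le L,\quad\|q(r')\|\le L,\quad\tfrac12\|q(r)+q(r')\|>L-\delta .
\]
Since $\delta$ is arbitrary, uniform convexity shows that $q(r)$ is Cauchy as $r\downarrow0$. Hence $x\in D(A)$.
\end{proof}

\end{document}
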